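\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\vol}{vol}
\newcommand{\hvol}{\widehat{\vol}}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{quest}{Question}

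\title{K\"ahler-Einstein Metrics on Gushel-Mukai Manifolds\\ and their Degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every Gushel-Mukai manifold of dimension four, five or six is K-stable, and so carries a K\"ahler-Einstein metric. This was previously known for the general member of each family. In dimensions four and five we also identify the normalization of the compactified moduli space of these metrics with an explicit GIT quotient of the space of Lagrangian data. The main step is a description of the possible degenerations, based on the comparison between local and global volumes.
\end{abstract}

\section*{Introduction}

This paper is about the K\"ahler-Einstein (KE) equation $\mathrm{Ric}(\omega)=\omega$ on Gushel-Mukai (GM) manifolds. These are the smooth dimensionally transverse intersections
$$X=\mathrm{Cone}(Gr(2,5))\cap\p^{n+4}\cap Q\subseteq\p^{10},\qquad 3\le n\le 6,$$
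with $Q$ a quadric. By the work of N. Gushel and S. Mukai \cite{Mu89}, they are the Fano $n$-folds of Picard rank one, index $n-2$ and degree ten. Like cubic fourfolds, they are closely tied to hyperk\"ahler geometry (compare \cite{IM11,DK18}).

A Fano manifold is KE exactly when it is K-polystable \cite{CDS15}, but this condition is hard to test on a given variety. One way around the difficulty is to determine the whole compactified moduli space of KE metrics. T. Mabuchi and S. Mukai did so for quartic Del Pezzo surfaces \cite{MM93}. In his Thesis \cite{Sp12}, C. Spotti proposed a general strategy along these lines. A volume comparison restricts the singularities of a KE limit in terms of its degree; for surfaces, his version of an estimate of G. Tian reads $|\Gamma|\deg X<12$ for each orbifold group $\Gamma$. The restriction forces the limit to embed in the same projective space as the smooth members. One then compares the compactification with a GIT quotient.

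This strategy has been carried out for Del Pezzo surfaces \cite{OSS16}, intersections of two quadrics \cite{SS17}, and cubic threefolds and fourfolds \cite{LX19,Li22}; for cubics of higher dimension and for quartics see \cite{LX26}. Less is known about GM manifolds. H. Abban and Z. Zhuang proved that all GM threefolds are K-stable \cite{AZ23}. Y. Liu and L. Wang proved that a \emph{general} special GM manifold is K-stable in each dimension \cite{LW24}, and by openness the same holds for a general GM manifold. This leaves the following:

\begin{quest}
Does every GM manifold admit a KE metric? What is the compactified moduli space?
\end{quest}

We answer the first part completely, and the second, up to normalization, in dimensions four and five.

\begin{mthm}\label{A}
Every GM manifold of dimension $4$, $5$ or $6$ is K-stable. Hence all GM manifolds admit a KE metric.
\end{mthm}

Let $V_6=\C^6$. Let $I_n$ be the variety of pairs $(A,V_5)$, where $A\subseteq\Lambda^3V_6$ is Lagrangian, $V_5\subseteq V_6$ is a hyperplane and $\dim(A\cap\Lambda^3V_5)\geq5-n$. Thus $I_5=LG(10,20)\times\p^5$, and $I_4$ is a normal divisor in it. Let $\Mb_n$ be the normalization of the closure, in the K-moduli space, of the locus of K-stable GM $n$-folds.

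\begin{mthm}\label{B}
For $n=4,5$ there is an isomorphism
$$\Mb_n\cong I_n\git_{\cO(5,\,4n-8)}\,SL(V_6),$$
which sends a GM manifold to its Lagrangian data.
\end{mthm}

For GM manifolds the volume comparison does not make the limit $L$ of the hyperplane class Cartier, even when combined with the recent proof of the ordinary double point gap. It only makes $2L$ Cartier. We therefore apply volume estimates a second time, to the base locus of $|L|$. The idea of studying $|L|$ through a K3 section goes back to Y. Liu's work on cubic fourfolds \cite{Li22}. We also use the semistability of the tangent sheaf to restrict a degeneration, as A. H\"oring and T. Peternell do for projective space \cite{HP24}. Two of the results we quote, stated in Theorem \ref{gap}, are preprints of 2026.

\subsection*{Outline of the content}

\emph{Section 1} collects definitions and known results. In \emph{Section 2} we prove that $L$ is very ample on every K-polystable limit, and in \emph{Section 3} we find the equations of the limits. \emph{Section 4} contains the comparison with the GIT quotient and the proofs of the two Theorems.

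\section{Main definitions and known results}

In this section we recall the Lagrangian description of GM varieties and the facts on K-stability that we need. Except in Section \ref{six}, $n$ is $4$ or $5$.

\subsection{GM varieties and Lagrangian data}

\begin{defi}
A \emph{GM variety} is an $n$-dimensional subscheme $X\subseteq\p^{n+4}$ defined by the five Pfaffians of a skew $5\times5$ matrix of linear forms, together with one more quadric $q$.
\end{defi}

The smooth GM varieties are the GM manifolds. They have Picard group $\Z\cO(1)$ and finite automorphism group \cite{DK18}.

Let $W$ be the space of linear forms and $V_6$ the space of quadrics containing $X$. The span $V_5\subseteq V_6$ of the Pfaffians is intrinsic, being the smallest subspace that carries the linear syzygies. After trivializing $\det V_5$, the matrix becomes a map $\mu:W^*\to\Lambda^2V_5$ such that $v\in V_5$ is the quadric $v\wedge\mu(x)\wedge\mu(x)$. View $q$ as a map $W^*\to W$, and identify $\Lambda^3V_5$ with $(\Lambda^2V_5)^*$. Suppose $X$ is not a cone, that is, $\ker\mu\cap\ker q=0$. Then
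\begin{equation}\label{lag}
A=\{\xi+q\wedge\mu(x)\ |\ \xi\in\Lambda^3V_5,\ x\in W^*,\ \mu^*\xi+q(x)=0\}\subseteq\Lambda^3V_6
\end{equation}
is a Lagrangian subspace. It does not depend on the choice of $q$, and it varies algebraically in families. The pair $(A,V_5)$ is the \emph{Lagrangian data} of $X$ \cite{IM11,DK18}. We put $j=\dim(A\cap\Lambda^3V_5)$.

\begin{thm}[O. Debarre, A. Kuznetsov \cite{DK18}]\label{DK}
The Lagrangian data of GM $n$-folds are exactly the pairs in which $A$ contains no nonzero decomposable vector and $j$ equals $5-n$ (ordinary case) or $6-n$ (special case).
\end{thm}

\begin{lem}\label{det}
A GM variety which is not a cone and has $j\le6-n$ is determined by its Lagrangian data.
\end{lem}

\begin{proof}
Let $K=\ker\mu$ and let $K_0$ be the radical of $q|_K$. By \eqref{lag}, $j=5-n+\dim K+\dim K_0$. Hence $K_0=0$, $\dim K=j+n-5$ and $W^*=K\oplus K^\perp$. The Lagrangian $A$ determines the subspace $\mu(K^\perp)\cong K^\perp$ and the form $q$ on it.
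\end{proof}

\subsection{Limits and K-moduli}

By a \emph{limit} we mean a K-semistable $\Q$-Fano variety $X$ that is the special fiber of a $\Q$-Gorenstein family $\cX$ over a smooth pointed curve, whose other fibers are GM $n$-folds. After a base change, the hyperplane class extends to a $\Q$-Cartier Weil divisor $\cL$ on $\cX$. Let $L$ be its restriction to $X$. As in \cite[Section 3]{Li22}, Kawamata-Viehweg vanishing gives
$$-K_X\sim(n-2)L,\qquad L^n=10,\qquad h^0(X,L)=n+5.$$
Moreover $\bigoplus_iH^0(X,iL)$ is Cohen-Macaulay, and all its elements lift to $\cX$.

For a prime divisor $E$ over $X$, let $A_X(E)$ be the log discrepancy and put $S(E)=\frac1{10}\int_0^\infty\vol(L-tE)\,dt$. By the criterion of K. Fujita and C. Li, K-semistability means that
\begin{equation}\label{FL}
A_X(E)\geq(n-2)\,S(E)\quad\text{for all }E.
\end{equation}
We refer to \cite{Xu25} for this criterion and for the following facts. K-semistability and K-stability are open conditions. The K-moduli space is a projective good moduli space, on which the CM line bundle $\lambda$ is ample. K-polystable $\Q$-Fano varieties are KE. By \cite{LW24}, the K-stable GM $n$-folds form a dense open subset of their irreducible family, so $\dim\Mb_n=20+n$.

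Two more results will be used.

\begin{thm}[CM minimization; \cite{LX14,BX19}, compare \cite{Xu21}]\label{min}
Among the flat polarized fillings of a family of $\Q$-Fano varieties over a punctured curve, a $\Q$-Gorenstein filling with K-semistable special fiber has the smallest CM degree.
\end{thm}

\begin{thm}[S. Druel, H. Guenancia, M. P\u aun \cite{DGP24}]\label{DGP}
On a KE $\Q$-Fano variety, the extension of $T_X$ by $\cO_X$ with class $c_1(X)$ is slope polystable with respect to $-K_X$.
\end{thm}

\subsection{Volume comparison}

Let $\theta(x)=\hvol(x,X)/n^n\in(0,1]$ be the volume density of a klt point. It is multiplied by the degree under finite quasi-\'etale local covers \cite{XZ21}. At a general point of a subvariety, it equals the density of a transversal slice \cite[Section 2.3]{Li22}. For a hypersurface singularity of order $d$ with respect to weights $w_i$ on $\C^{n+1}$, one has the standard estimate
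\begin{equation}\label{hyp}
\hvol\le\Big(\sum w_i-d\Big)^n\,d\Big/\prod w_i.
\end{equation}
The sharp form of the volume comparison, due to Y. Liu \cite{Li18}, gives at every point of a limit
\begin{equation}\label{BG}
\theta(x)\geq10\Big(\frac{n-2}{n+1}\Big)^n\geq\frac{32}{125}>\frac14 .
\end{equation}

\begin{thm}\label{gap}
Let $x\in X$ be a klt point of dimension $r\geq2$.
\begin{enumerate}
\item \textup{(OpenAI \cite{OA26})} If $x$ is singular, then $\hvol(x,X)\le2(r-1)^r$.
\item \textup{(J. Han \cite{Ha26})} If a divisor of log discrepancy at most $1$ has center $x$, then $\hvol(x,X)\le r^{r-1}$.
\end{enumerate}
\end{thm}

We use the first part only for $r=4,5$, and the second only for $r=3,4$.

\section{The linear system $|L|$ on a limit}

Throughout this section $X$ is a K-polystable limit. We first bound the Cartier index of $L$. Then we show that the image of $X$ under $|L|$ is not a scroll and has dimension $n$. A last volume estimate gives the main result of the section:

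\begin{thm}\label{VA}
The divisor $L$ is Cartier and very ample, and it embeds $X$ in $\p^{n+4}$ as an arithmetically Gorenstein variety.
\end{thm}

\subsection{First consequences of the volume comparison}

\begin{lem}\label{index}
Every $\Q$-Cartier Weil divisor on $X$ has local index at most $3$. The divisor $2L$ is Cartier, and $L$ is Cartier in codimension two.

If $n=4$ and $L$ is not Cartier along a curve, then the transversal singularity at a general point of the curve is the quotient of an ordinary double point by $-1$.
\end{lem}

\begin{proof}
The first claim follows from \eqref{BG}. Suppose $L$ is not Cartier at $x$, and let $\tilde\cX$ be the local index one cover of $\cL$. Its special fiber $\tilde X$ is the index one cover of $L$, and is Gorenstein. The covering group acts freely on the other fibers. If $\tilde X$ were smooth, linearizing the action would produce a fixed section. So $\tilde X$ is singular.

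By Theorem \ref{gap}, $\tilde X$ has density less than $2/3$. Hence the index is $2$, and the density of $\tilde X$ is at least $64/125>1/2$. Du Val singularities have density at most $1/2$, so $L$ is Cartier in codimension two.

For the last claim, a transversal slice of $\tilde X$ is a canonical Gorenstein threefold with $\hvol\geq27\cdot64/125>27/2$. By Theorem \ref{gap} no crepant divisor is centered at its singular point. So it is a cDV singularity $\{f=0\}\subseteq\C^4$ \cite[Section 5.3]{KM98}. We may take the involution to be linear, and $f$ and its deformation to be semi-invariant.

The nearby fibers contain no fixed point, so $f$ is invariant. Next, $f$ vanishes only at $0$ on the fixed subspace. If that subspace were nonzero it would be a line, and the zero of $f$ on it would persist in the deformation. Thus the involution is $-1$ and $f$ is even. If the Hessian of $f$ were degenerate, \eqref{hyp} with weights $(2,2,2,1)$ would give $\hvol\le27/2$.
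\end{proof}

The next Lemma is our way of applying \eqref{FL} to base loci.

\begin{lem}\label{mixed}
Suppose that a nonzero subspace of $H^0(X,L)$ vanishes to order at least $w>0$ along a divisor $E$ over $X$. Let $M'$ be the free part of this subsystem on a resolution, and put $y_i=L^{n-i}M'^i$. Then $10=y_0\geq y_1\geq\dots\geq y_n$ is log-concave, and
$$S(E)\geq\frac1{10}\int_0^w\vol(L-tE)\,dt\geq\frac{w}{10(n+1)}\sum_{i=0}^ny_i .$$
\end{lem}

\begin{proof}
The divisors $L$ and $M'$ are nef, and $L-M'\geq wE$. This gives monotonicity, and log-concavity is the Khovanskii-Teissier inequality. Now integrate $\vol(L-swE)\geq((1-s)L+sM')^n$ over $s\in[0,1]$.
\end{proof}

We fix some notation. Let $Z\subseteq\p^{n+4}$ be the image of $X$ under $|L|$, and let $k=\dim Z$. Choose a log resolution $\pi:Y\to X$ of the base locus, and write $\pi^*L=M+\sum w_EE$ with $M$ free. Note that $w_E\in\frac12\Z$. Then
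$$K_Y+(n-2)M+B\sim0,\qquad B=\sum(1-a_E)E,\qquad a_E=A_X(E)-(n-2)w_E\in\Z .$$
Put $m_i=L^{n-i}M^i$. We may assume that $Y\to Z$ factors through a morphism $Y\to Z'$ with connected fibers, where $Z'$ is smooth of dimension $k$. Then $Z'$ is rationally connected, and $M$ is the pull-back of a free and big divisor $H$ on $Z'$ with $h^0(H)=n+5$.

\subsection{The image is not a scroll}

\begin{prop}\label{scroll}
$Z$ is not a variety of minimal degree.
\end{prop}

\begin{proof}
Otherwise $Z$ has degree $n+5-k\geq5$, so it is a rational normal scroll of some type $e_1\geq\dots\geq e_k\geq0$ with $\sum e_i=n+5-k$. Write $h$ and $f$ for its hyperplane and ruling classes. Let $F\subseteq X$ be a prime divisor dominating a general ruling. We show that $S(F)>1/(n-2)$, contradicting \eqref{FL}. The tool is Lemma \ref{mixed}, applied to $|h-wf|$.

\begin{itemize}
\item If $e_1\geq3$, take $w=3$. Then $S(F)\geq3/(n+1)>1/(n-2)$.

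\item If $e_1=e_2=2$, take $w=2$. Then $y_1>0$, which suffices for $n=5$. For $n=4$ the type is $(2,2,1,0)$ or $(2,2,2)$. In the first case $y_1\geq M^3M'\geq3$. In the second the fibers over $Z$ are curves of $L$-degree at least $\frac12$, so $y_1\geq LM^2M'\geq2$ and $y_2\geq LMM'^2\geq1$. In both cases $S(F)\geq26/50$.

\item If $n=5$ and the type is $(1,1,1,1,1)$ or $(2,1,1,1,0)$, take $w=1$. The system $|h-f|$ maps $Z$ onto $\p^4$, so $y_4\geq1$. Log-concavity gives $\sum y_i\geq\sum_{i=0}^410^{1-i/4}>21$, and $S(F)>1/3$.
\end{itemize}

There remains $n=4$ with type $(2,1,1,1)$. Take $w=1$. Here $h-f$ is free, and $h^{4-i}(h-f)^i=5-i$. If $X\dashrightarrow Z$ is not birational, then $y_i\geq2(5-i)$ and $S(F)\geq30/50$.

Suppose it is birational. A general curve $\Gamma_i$ of class $h^{3-i}(h-f)^i$ satisfies $-K_Z\cdot\Gamma_i=(4h-3f)\cdot\Gamma_i=17-4i$. The variety $X$ is canonical, since $K_X\sim-2L$ is Cartier. Hence the transform of $\Gamma_i$ satisfies $2L\cdot\Gamma_i\geq17-4i$. This gives
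$$y_1\geq\tfrac{13}2,\qquad y_2\geq\tfrac92,\qquad y_3\geq\tfrac52,\qquad y_4=1.$$
Also $\vol(L-tF)\geq\vol(h-tf)\geq(2-t)^4$ for $1\le t\le2$. Therefore $10\,S(F)\geq\frac{49}{10}+\frac15>5$.
\end{proof}

\subsection{The image has maximal dimension}

When $k\geq n-1$, let $D_1,\dots,D_{n-2}\in|L|$ be general. Let $\Sigma\subseteq Y$ be the smooth irreducible surface cut out by the corresponding members of $|M|$. Then $K_\Sigma+B|_\Sigma\sim0$.

\begin{lem}\label{adj}
A curve with coefficient $1$ in $B|_\Sigma$ has genus at most one. If $\Sigma$ is not uniruled, then $D_1\cap\dots\cap D_{n-2}$ is a K3 surface with Du Val singularities, birational to $\Sigma$, and $L$ is Cartier.
\end{lem}

\begin{proof}
Start from $K_X+\sum D_i\sim0$ and apply adjunction $n-2$ times, normalizing at each step. Differents are effective. So the normalization of $\pi(\Sigma)$, and hence its minimal resolution $\Sigma_0$, carries an effective boundary crepant to $B|_\Sigma$. Write $K_{\Sigma_0}+B_0\sim0$ with $B_0\geq0$. A curve with coefficient $1$ is either exceptional over $\Sigma_0$, hence rational, or has genus at most one by adjunction on $\Sigma_0$.

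If $\Sigma$ is not uniruled, then $B_0=0$. So the different vanishes and the singularities are Du Val. By inversion of adjunction, $\pi(\Sigma)$ is normal and is a connected component of $\bigcap D_i$. This intersection is connected, so it equals $\pi(\Sigma)$. It is a K3 surface because the section ring of $L$ is Cohen-Macaulay.

A point $x$ where $L$ is not Cartier is a base point, so it lies on this surface. Lift the $D_i$ to $\cX$. They cut out a threefold which near $x$ is a deformation of a Du Val point, hence a hypersurface in $\C^4$. Its link is simply connected \cite{Mi68}. Now restrict the index one cover of $\cL$ to this threefold. The result is Cohen-Macaulay and has a single point over $x$. It is \'etale away from $x$, because the different vanishes. This is a connected double cover of the link, a contradiction.
\end{proof}

\begin{prop}\label{big}
We have $k=n$.
\end{prop}

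\begin{proof}
Suppose $k<n$. Let $d=H^k$, and let $p$ be the genus of the curve cut on $Z'$ by $k-1$ general members of $|H|$. Since $h^1(\cO_{Z'})=0$, Kawamata-Viehweg vanishing has two consequences. First, $|H|$ restricts to a complete series on this curve. Second, $p\le h^0(K_{Z'}+(k-1)H)$.

If $p=0$ then $Z$ has minimal degree, which is excluded. So $p\geq1$, $k\geq2$ and $d\geq n+6-k\geq7$. If $p=1$, then $d=n+6-k$ and $Z'\to Z$ is birational.

\smallskip
\emph{Step 1: either $k=n-1$, or $(n,k,p)=(5,3,1)$.}
Let $J^1(L)$ be the reflexive sheaf of $1$-jets of $L$. It has rank $n+1$ and determinant $K_X+(n+1)L\sim3L$. Up to a twist it is dual to the extension in Theorem \ref{DGP}, so it is semistable.

Outside codimension two, $\varphi:X\dashrightarrow Z'$ is a morphism and $\varphi^*J^1(H)$ injects into $J^1(L)$. Along a fixed component of $|L|$ of multiplicity $w$, the determinant of this injection vanishes to order at least $(k+1)w-1\geq kw$. Comparing slopes,
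$$\varphi^*(K_{Z'}+(k-1)H)\cdot L^{n-1}+2m_1+k(10-m_1)\le\frac{30(k+1)}{n+1}.$$
The first term is nonnegative, and the other two add up to at least $20$. Hence $k\geq3$. If $(n,k)=(5,3)$ the first term vanishes, so $K_{Z'}+2H$ does not move and $p=1$.

\smallskip
\emph{Step 2: the case $k=n-1$.}
The surface $\Sigma$ is fibered over a curve of genus $p\geq1$. By Lemma \ref{adj} it is uniruled, so the general fiber $C$ of $Y\to Z'$ is rational. Put $\ell=L\cdot C\in\frac12\Z$. Since $\ell d=m_{n-1}\le10$, we have $\ell\in\{\frac12,1\}$.

Call an exceptional or fixed divisor $E$ \emph{horizontal} if it dominates $Z'$. Such a divisor lies over the base locus, so $w_E\geq\frac12$. Summing over horizontal divisors,
$$\sum w_E\,E\cdot C=\ell,\qquad\sum(A_X(E)-1)\,E\cdot C=(n-2)\ell-2 .$$
From $m_{n-1}\geq7\ell$ and Lemma \ref{mixed} we obtain a bound $S(E)\geq\kappa w_E$. For $\ell=1$ we can take $\kappa=31/50$ if $n=4$, and $\kappa=7/10$ if $n=5$, the latter by log-concavity. For $\ell=\frac12$ we can take $\kappa=2/5$.

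If $\sum E\cdot C=1$, then $w_E=\ell$ and $A_X(E)=(n-2)\ell-1$. This violates \eqref{FL} in all four cases. Therefore $\ell=1$, $\sum E\cdot C=2$, and each horizontal $E$ has $w_E=\frac12$.

Now $A_X(E)\in\frac{n-2}2+\Z$, and $A_X(E)\geq1$: for $n=4$ it is a positive integer, and for $n=5$ we use \eqref{FL}. The second relation above then forces $A_X(E)=\frac{n-2}2$, that is, $a_E=0$. By Lemma \ref{adj}, the curve $E\cap\Sigma$ has genus at most one. It dominates the base of $\Sigma$, so $p=1$.

\smallskip
\emph{Step 3: contradiction for $n=5$.}
We now know that $Z$ is linearly normal, of dimension at most $4$ and degree $d=\mathrm{codim}\,Z+2\geq7$. We claim that any such variety has a hyperplane section containing twice a moving divisor.

For a cone this follows by induction on the dimension. If $Z$ is singular and not a cone, projection from a singular point maps it birationally onto a scroll of degree $d-2\geq5$, and this scroll has $e_1\geq2$. If $Z$ is smooth, it is an elliptic curve, a Del Pezzo surface of degree $7$ or $8$, or $\p^3$ or its blow-up at a point \cite{Fu90}. The claim is clear in these cases.

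Thus $L\sim2F+F'$, with $F$ a prime divisor on $X$ and $F'\geq0$. Concavity of $\vol^{1/5}$ gives $\vol(L-tF)\geq10(1-t/2)^5$, whose integral already makes $S(F)\geq\frac13$. By \eqref{FL} the two functions coincide. Comparing derivatives at $t=0$ \cite{BFJ09} gives $L^4\cdot F=5$, so $F'=0$.

By Lemma \ref{index}, the local index of $F$ divides $4$ and is at most $3$. So $L\sim2F$ is Cartier. If $k=4$, this contradicts $w_E=\frac12$. If $k=3$, we use F. Ambro's ladder theorem \cite{Am99}: when $L$ is Cartier, three general members of $|L|$ cut out a K3 surface with Du Val singularities. On this surface $h^0(L)=7$, so $k\geq4$, a contradiction.

\smallskip
\emph{Step 4: contradiction for $n=4$.}
Here $k=3$ and $d=7$, and a horizontal divisor $E$ has $A_X(E)=1$ and $w_E=\frac12$. Its center lies in the non-Cartier locus of $L$. It is not a point, by \eqref{BG} and Theorem \ref{gap}. So it is a curve, with normalization $\Gamma$.

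By Lemma \ref{index}, the transversal singularity is the anticanonical cone over $\p^1\times\p^1$. Its only crepant divisor is obtained by blowing up the vertex. Hence $E\to\Gamma$ is birationally a fibration in smooth quadrics, on which $|M|$ induces a subsystem of $|\cO(1,1)|$. The map $E\to Z$ has degree $1$ or $2$.

Suppose this subsystem is not complete. Then $Z$ is swept out by planes, with one or two through a general point. If there is one, then $p=0$, as $Z$ is rationally connected. If there are two, they meet in a line through that point. Then any two planes of the family meet in a line, and these lines are not all equal, so $Z=\p^3$. Both conclusions are false, so the subsystem is complete.

The direct image $\mathcal E$ of $M|_E$ on $\Gamma$ thus has rank $4$. It maps $E$ birationally onto a divisor $E'\subseteq\p(\mathcal E)$ of class $2\xi+\beta f$, where $\xi$ is the tautological class and $f$ the fiber. This divisor is normal. Indeed, if it were singular along a plane $x=t=0$ in a fiber, then $x/t$ would be a local section of $\mathcal E$, which is absurd.

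Put $\delta=\deg\mathcal E$. The discriminant has degree $2\delta+4\beta\geq0$. By adjunction on $E'$, the curve $E\cap\Sigma$ has genus $\delta+\beta+2g(\Gamma)-1$, so $\delta+\beta\le2$. Therefore
$$7\le M^3\cdot E=2\delta+\beta=3(\delta+\beta)-(\delta+2\beta)\le6,$$
which is the required contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{VA}}

By Propositions \ref{scroll} and \ref{big}, $M^n\geq6$. Let $E$ be a divisor with $w_E>0$. Take an Okounkov body of $L$ whose first coordinate is $\mathrm{ord}_E$. The first coordinate of its barycenter is $S(E)$. The part where $\mathrm{ord}_E\geq w_E$ has relative volume at least $M^n/10\geq3/5$.

By Gr\"unbaum's inequality \cite{Gr60}, a half-space containing the barycenter has relative volume at least $(n/(n+1))^n$. For $n=4,5$ this exceeds $2/5$. Hence $S(E)>w_E$, and \eqref{FL} gives $a_E>0$. The same holds when $w_E=0$, because $X$ is klt.

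As the $a_E$ are integers, $B\le0$. So $K_\Sigma$ is effective. By Lemma \ref{adj}, $L$ is Cartier and $\bigcap D_i$ is a K3 surface with Du Val singularities. On this surface $L$ is neither unigonal nor hyperelliptic, since $Z$ is $n$-dimensional and not of minimal degree. By B. Saint-Donat \cite{SD74}, its section ring is generated in degree one. The section ring of $X$ is Gorenstein, and the equations of the $D_i$ form a regular sequence in it. So it too is generated in degree one. \qed

\section{The equations of the limits}

Every limit degenerates to a K-polystable one. By openness, Theorem \ref{VA} therefore holds for all limits. In this section we show that, with one possible family of exceptions, they are GM varieties.

Let $\Theta\subseteq\p^8$ be the scroll of type $(2,1,1,0,0)$. It has bihomogeneous coordinates $u_0,u_1$ of class $f$, $x$ of class $h-2f$, $y_1,y_2$ of class $h-f$, and $z_1,z_2$ of class $h$.

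\begin{thm}\label{eq}
Let $X$ be a limit. Then one of the following holds:
\begin{itemize}
\item $X$ is a GM variety which is not a cone;
\item $n=4$, and $X$ is a divisor of class $3h-2f$ on $\Theta$ (we call $X$ \emph{trigonal}).
\end{itemize}
A K-polystable trigonal limit has an equation which does not involve $u_0,u_1$:
\begin{equation}\label{trig}
x\,q_0(z_1,z_2)+z_1q_1(y_1,y_2)+z_2q_2(y_1,y_2)=0,
\end{equation}
where the $q_i$ are quadratic forms.
\end{thm}

\begin{proof}
$X$ is not a cone, since blowing up a vertex would violate \eqref{FL}. A general curve section $C$ is a smooth canonical curve of genus six, with the same graded Betti numbers as $X$. There are three cases \cite{Sc86}.

\smallskip
\emph{Case 1: $C$ is neither trigonal nor a plane quintic.}
Then $C$ is a quadric section of an arithmetically Gorenstein quintic surface, defined by five quadrics with five linear syzygies. Let $K\subseteq V_6\otimes W$ be the space of linear syzygies of $X$. For a general $(n-1)$-dimensional subspace $T\subseteq W$, there is thus a nonzero $\alpha\in V_6^*$ with $\alpha(K)\subseteq T$.

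Containing a given nonzero vector is a condition of codimension $6$ on $T$, while $[\alpha]$ varies in $\p^5$. So $\alpha(K)=0$ for some $\alpha\neq0$. The five quadrics in $\ker\alpha$ restrict to the equations of the quintic surface, and all the syzygies of these equations lift. Hence the five quadrics define an arithmetically Gorenstein scheme of codimension three. They are Pfaffians by \cite{BE77}, and $X$ is a GM variety.

\smallskip
In the other two cases the quadrics through $C$ cut out a smooth surface of degree four. The quadrics through $X$ then cut out an $(n+1)$-fold of minimal degree.

\smallskip
\emph{Case 2: $C$ is a plane quintic.}
The $(n+1)$-fold is a cone over the Veronese surface. So $X$ is a quintic in $\p(1^3,2^{n-1})$, with equation
$$x_1q_1(y)+x_2q_2(y)+x_3q_3(y)+O(|x|^3)=0 .$$
Let $\Pi=\{x=0\}\cong\p^{n-2}$, and let $\Pi^\circ\subseteq\Pi$ be the complement of the common zeros of the $q_i$. Along $\Pi^\circ$ the variety $X$ has transversal $A_1$ singularities. Its orbifold normal bundle there is $N=\ker(\cO(1)^3\to\cO(5))$. So the sheaf of local first order deformations is $(\det N)^2=L^{-2}$.

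The leading term of the smoothing $\cX$ is a nonzero section of this sheaf on $\Pi^\circ$. By Hartogs' Theorem, $\Pi\setminus\Pi^\circ$ must contain a divisor. Let $\tau=0$ be its equation at a general point. In the orbifold chart, the equation of $X$ lies in the ideal $\tau\,(x)+(x)^3$. Apply \eqref{hyp} with weight $1$ on the $x_i$, weight $2$ on $\tau$ and weight $\frac23$ on the other coordinates. The chart has density at most $4/9$. Thus $\theta\le2/9$, contradicting \eqref{BG}.

\smallskip
\emph{Case 3: $C$ is trigonal.}
Now $X$ is a divisor of class $3h-2f$ on a scroll of type $(e_1,\dots,e_{n+1})$, with $\sum e_i=4$. Let $i\geq0$ be the lowest degree in $u_0,u_1$ of a term of its equation. Consider the test configuration that scales $u_0,u_1$ and keeps these lowest terms.

Let $\epsilon$ be the fiber class of its compactification over $\p^1$. The ambient family of scrolls has the relations $\epsilon^2=(f-\epsilon)^2=\prod_l(h-e_lf)=0$. The total space has class $3h-2f-i\epsilon$. On the total space we find
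$$K_{\mathrm{rel}}=-(n-2)h+(2-i)\epsilon,\qquad h^{n+1}=32+3\sum e_l^2-4i .$$
So the Donaldson-Futaki invariant $-(-K_{\mathrm{rel}})^{n+1}$ is a positive multiple of
$$24-9\sum e_l^2-48i\quad(n=5),\qquad\qquad 6-\sum e_l^2-7i\quad(n=4).$$
Since $\sum e_l^2\geq4$, K-semistability forces $n=4$, and the type is $(1,1,1,1,0)$ or $(2,1,1,0,0)$.

In the first type the vertex is a point. So $f$ is Cartier on a general hyperplane section of $X$, which is a klt Fano limit of GM threefolds. Line bundles on it extend to the nearby fibers, whose Picard group is generated by a class of degree $10$. This is impossible, as $f\cdot h^2=3$.

In the second type, $i=0$ and the invariant vanishes. If $X$ is K-polystable, the total space is then normal in codimension one, because otherwise its normalization would destabilize $X$. Being Cohen-Macaulay, it is normal, and so it is a product. This gives \eqref{trig}.
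\end{proof}

\section{Comparison with the GIT quotient}

In this section we express the CM line bundle through the Lagrangian data and prove Theorem \ref{B}. We then check that GM manifolds give GIT stable points and deduce Theorem \ref{A}.

\subsection{The CM line bundle}

Write $\cO(1,0)$ for the Pl\"ucker class on $LG(10,20)$ and $\cO(0,1)$ for the hyperplane class on $\p^5$. We use their $SL(V_6)$-linearizations, regarded as $\Q$-line bundles on $[I_n/PGL(V_6)]$.

\begin{prop}\label{CM}
For a family of GM varieties which are not cones, $\lambda$ is functorially isomorphic to the pull-back of $3(n-2)^n\,\cO(5,4n-8)$.
\end{prop}

\begin{proof}
Let $\cW$ and $\cV_5\subseteq\cV_6$ be the bundles formed by $W$ and $V_5\subseteq V_6$, and put $\cN=\cV_6/\cV_5$. Let $w,p,\nu$ be the classes of $\det\cW,\det\cV_5,\cN$. The Pfaffians have the resolution
$$0\to\cD(-5)\to\cV_5^*\otimes\cD(-3)\to\cV_5(-2)\to\cO,\qquad\cD^2=\det\cV_5 .$$
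Taking the sixth quadric into account, the relative canonical class is $-(n-2)\cL+w-p/2-\nu$, and the push-forward of $\cL^{n+1}$ is $10w-3p-5\nu$. Hence
$$\lambda=-(-K_{\mathrm{rel}})^{n+1}=(n-2)^n\big(30w-(2n+11)p-5(n+4)\nu\big).$$

By \eqref{lag}, $A\otimes\cD^{-1}$ is the kernel of a surjection
$$(\Lambda^3\cV_5\otimes\cD^{-1})\oplus(\cW^*\otimes\cN)\longrightarrow\cW .$$
Its determinant has class $p-2w+(n+5)\nu$, while that of $\Lambda^3\cV_6\otimes\cD^{-1}$ has class $10\nu$. Thus
$$\cO(1,0)=2w-p-n\nu,\qquad\cO(0,1)=\nu-\tfrac16(p+\nu),$$
and the formula follows by substitution.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

Let $\cH$ be the normalization of the locus of limits in the Hilbert scheme of $\p^{n+4}$. By Theorem \ref{VA}, $\Mb_n=\cH\git PGL(n+5)$. A general GM manifold is K-stable and is determined by its Lagrangian data. So Proposition \ref{CM} identifies, for divisible $r$, the rational sections of $\lambda^r$ on $\Mb_n$ with the invariant rational sections of the corresponding power of $\cO(5,4n-8)$ on $I_n$. We show that the two notions of regularity agree.

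Let $\sigma$ be regular on $I_n$. Then it is regular on the open subset of $\cH$ parametrizing GM varieties. By Theorem \ref{eq}, the complement is empty for $n=5$. For $n=4$ its image in $\Mb_4$ consists of varieties of the form \eqref{trig}, so it has dimension at most $8$. As $\Mb_4$ is normal of dimension $24$, $\sigma$ is regular on $\Mb_n$.

Conversely, let $\sigma$ be regular on $\Mb_n$. Let $\cP$ be the smooth irreducible variety of pairs $(\mu,q)$ defining GM varieties which are not cones. Take a curve germ in $\cP$ whose general fiber is K-stable. After a base change it has a K-semistable filling, on which $\sigma$ is regular. By Theorem \ref{min}, $\sigma$ is regular on the original germ too. So $\sigma$ is regular on $\cP$.

It remains to see that a general point of each divisor of $I_n$ comes from $\cP$. A point with $j=5-n$ determines an injective $\mu$ and a form $q$. These define a GM variety unless $q$ is a combination of the Pfaffians, which happens in codimension greater than one. The locus $j>5-n$ has codimension two in $I_4$. In $I_5$ it is an irreducible divisor, whose general point comes from a special GM fivefold. Since $I_n$ is normal, $\sigma$ is regular on $I_n$.

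The two section rings therefore agree in divisible degrees. As $\lambda$ is ample on $\Mb_n$, the Theorem follows. \qed

\medskip
The proof also shows the following. If a point of $\cH$ is a GM variety, then its Lagrangian data are semistable, and they represent its image in $\Mb_n$.

\subsection{Stability of smooth Lagrangian data}

\begin{prop}\label{GIT}
The Lagrangian data of a GM $n$-fold are stable with respect to $\cO(5,4n-8)$.
\end{prop}

\begin{proof}
Fix a nontrivial decreasing filtration on $V_6$ with weights $r_1,\dots,r_6$ of sum zero, and put $R=\max|r_i|$. For a subspace $U$ of a filtered space, let $\mathrm{wt}(U)$ be the sum of the weights of the induced filtration. By the Hilbert-Mumford criterion, we must show that
\begin{equation}\label{HM}
\mathrm{wt}(A)+\tfrac{4(n-2)}5\,\mathrm{wt}(V_5)<0 .
\end{equation}

Let $v\in V_6$ be a nonzero vector of weight $\rho$. The Lagrangian $N=v\wedge\Lambda^2V_6$ has weight $6\rho$. Put $A_1=A\cap N$ and $i=\dim A_1$. The image of $A$ in $\Lambda^3V_6/N\cong N^*$ is the annihilator of $A_1$, which has weight $\mathrm{wt}(A_1)-6\rho$. Hence
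$$\mathrm{wt}(A)\le2\,\mathrm{wt}(A_1)-6\rho .$$

Identify $N$ with $\Lambda^2(V_6/v)$. By Theorem \ref{DK}, $\p(A_1)$ misses $Gr(2,5)$, so $i\le3$. A nonzero $v\wedge\omega\in A_1$ has $\omega\wedge\omega\neq0$, and the weights of $\Lambda^4(V_6/v)$ are at most $R-\rho$. So $v\wedge\omega$ has weight at most $(R+\rho)/2$, and
\begin{equation}\label{est}
\mathrm{wt}(A)\le i(R+\rho)-6\rho .
\end{equation}
If $i=3$, the Chow form of $Gr(2,5)$ does not vanish at $A_1$. Then $A_1$ is $SL(V_6/v)$-semistable, so $\mathrm{wt}(A_1)\le\frac95\rho$ and $\mathrm{wt}(A)\le-\frac{12}5\rho$.

The same estimates hold for $A^\perp\subseteq\Lambda^3V_6^*$, which has the same weight as $A$ and no decomposable vectors. One of $V_6$, $V_6^*$ contains a vector of weight $R$. Using it, we get $\mathrm{wt}(A)\le-2R$ for every value of $i$.

Now put $\rho=\mathrm{wt}(V_5)\le R$. The last bound proves \eqref{HM} if $n=4$, and also if $n=5$ and $\rho<5R/6$. In the remaining case apply \eqref{est} to $A^\perp$ and to an equation of $V_5$. This covector has weight $\rho$, and $i=j\le1$. So $\mathrm{wt}(A)+\frac{12}5\rho\le R-\frac{13}5\rho<0$.
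\end{proof}

\subsection{Proof of Theorem \ref{A} in dimensions four and five}

Let $X$ be a GM $n$-fold. By Proposition \ref{GIT} and Theorem \ref{B}, it determines a point of $\Mb_n$. Let $o\in\cH$ lie on the closed orbit over this point.

Suppose a point of $\cH$ with the same image is a GM variety. Its Lagrangian data lie in the orbit of those of $X$, by stability. By Lemma \ref{det} it is isomorphic to $X$. In particular, if $X_o$ is a GM variety then $X\cong X_o$ is K-polystable. It is then K-stable, since $\mathrm{Aut}(X)$ is finite.

It remains to exclude that $n=4$ and $X_o$ has the form \eqref{trig}. In that case $GL(2)$, acting on $u_0,u_1$, fixes $o$. Let $U\subseteq\cH$ be an affine Luna slice at $o$. Let $\gamma$ be the center of $GL(2)$, parametrized so that the limit of an equation on $\Theta$ under $\gamma(t)$, as $t\to0$, consists of its terms of \emph{highest} degree in $u_0,u_1$.

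A general point of $U$ is K-stable, so its $\gamma$-orbit is closed and nontrivial. Hence $\C[U]$ has nonzero elements of both positive and negative weight. The Proj of each half of this graded domain maps onto $U\git\gamma$. It follows that
$$U^-=\{o'\in U\ |\ \textstyle\lim_{t\to0}\gamma(t)o'=o\}$$
has positive dimension. It is an $SL(2)$-invariant cone. By Borel's fixed point Theorem, it contains a point $o'\neq o$ fixed by a unipotent subgroup. Thus $X_{o'}$ has infinite automorphism group. By the previous paragraph, it is not a GM variety.

By Theorem \ref{eq}, $X_{o'}$ lies on a scroll projectively equivalent to $\Theta$, and $\gamma$ degenerates this scroll to $\Theta$. Such a scroll has the form $g\Theta$ with $\lim_{t\to0}\gamma(t)g\gamma(t)^{-1}=1$. Then $g^{-1}X_{o'}\subseteq\Theta$ also degenerates to $X_o$. So the terms of highest degree in $u_0,u_1$ of its equation are \eqref{trig}, which has degree zero. Hence $g^{-1}X_{o'}=X_o$, and the orbit of $o'$ is closed. This is impossible for a point of $U^-\setminus\{o\}$. \qed

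\subsection{Sixfolds}\label{six}

A GM sixfold $X$ is the double cover of $G=Gr(2,5)$ branched along an ordinary GM fivefold $Q$. We have just shown that $Q$ is K-stable.

The pair $(G,\frac34Q)$ degenerates to the projective cone over $Q$, with $\frac34$ times the section at infinity as boundary. This cone pair is K-semistable \cite{LL19,LZ22}, and so is $(G,\frac34Q)$. The homogeneous variety $G$ is K-polystable. For each divisor $E$ over $G$, the invariant $\beta_c(E)$ of the pair $(G,cQ)$, that is, the log discrepancy minus the expected order of vanishing, is affine in $c$. Hence $\beta_{1/2}(E)\geq0$.

If $\beta_{1/2}(E)=0$, then $\beta_0(E)=\beta_{3/4}(E)=0$. So $E$ is induced by a one parameter subgroup of $\mathrm{Aut}(G)$ \cite{BX19}, for which $Q$ has Hilbert-Mumford weight zero. But smooth quadric sections of $G$ are GIT stable: they form the complement of the discriminant hypersurface, and they all have finite stabilizer.

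Thus $(G,\frac12Q)$ is K-stable. By \cite{LZ22} the double cover $X$ is K-polystable. Its automorphism group is finite \cite{DK18}, so it is K-stable. Together with \cite{AZ23} and \cite{CDS15}, this completes the proof of Theorem \ref{A}. \qed

\section{Some concluding remarks}

We have not decided whether the varieties \eqref{trig} actually occur as limits of GM fourfolds; the proofs allow both possibilities. Nor have we described the compactification for sixfolds. The computation in Proposition \ref{CM} is valid for $n=6$ as well, which suggests the following:

\begin{quest}
Is the normalized K-moduli space of GM sixfolds the quotient of $LG(10,20)\times\p^5$ by $SL(V_6)$ with respect to $\cO(5,16)$?
\end{quest}

\end{document}
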